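\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\ecodim}{ecodim}
\DeclareMathOperator{\cid}{cid}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
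\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Multiplicity Ratios and Hironaka's Inequality for Flat Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R\to S$ be a flat local homomorphism in characteristic $p>0$. Lech's conjecture, recently proved, says that $e(S)/e(R)\geq 1$. We show that if the closed fiber is Cohen-Macaulay, then this ratio exceeds the increase in embedding codimension by at least one, and it bounds the type and the complete intersection defect of the fiber. The bounds are sharp, and they show that equality in Lech's inequality forces the fiber to be a complete intersection. We deduce that Hironaka's proposed inequality between Hilbert-Samuel functions holds in all large degrees for every flat local homomorphism in characteristic $p$, and in every degree when $e(S)<4e(R)$. We also obtain cases of the analogous inequality for $s$-multiplicity. The proofs rest on a sharp lower bound for the Dutta multiplicity of a short complex.
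\end{abstract}

\maketitle

\section{Introduction}

This paper studies how much worse the singularity of a local ring must become under a flat extension. We first bound a limit of Euler characteristics of Frobenius pullbacks, and then use that bound to show that the ratio of the two multiplicities controls the structure of the extension. This gives information about the Hilbert functions themselves, beyond their leading coefficients.

All rings are noetherian, and $\lambda$ denotes length. In characteristic $p>0$, the letter $q$ ranges over powers of $p$, and implied constants never depend on $q$.

\begin{definition}
Let $(R,\m)$ be a local ring of dimension $d$. Its \emph{Hilbert functions} are
\[H^{(0)}_R(t)=\lambda(\m^t/\m^{t+1}),\qquad H^{(i+1)}_R(t)=\sum_{u=0}^t H^{(i)}_R(u).\]
Its \emph{multiplicity} is $e(R)=\lim_{t\to\infty} d!\,H^{(1)}_R(t)/t^d$, and its \emph{embedding codimension} is $\ecodim R=\edim R-d$.
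\end{definition}

Let $(R,\m)\to(S,\n)$ be a flat local homomorphism, and let $f=\dim S-\dim R$. Lech conjectured that $e(R)\leq e(S)$ \cite{Lec60}. He proved that $\ecodim R\leq \ecodim S$, and that $H^{(1)}_R\leq H^{(1)}_S$ when the closed fiber is a zero-dimensional complete intersection \cite{Lec64}. Hironaka asked whether the last inequality needs any hypothesis on the fiber \cite{Hir70}. In its general form, the question is whether
\begin{equation}\label{eq:hironaka}
H^{(f+1)}_R(t)\leq H^{(1)}_S(t)\quad\text{for all }t;
\end{equation}
see \cite{Her94} for an account of this problem. Ma proved Lech's conjecture in dimension three in equal characteristic \cite{Ma17} and for standard graded base rings over perfect fields \cite{Ma23}. A proof in full generality appeared in 2026 \cite{OAI26}. That theorem does not give \eqref{eq:hironaka} even for large $t$, because it leaves the case $e(R)=e(S)$ undecided.

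In positive characteristic, Taylor \cite{Tay18} placed $e(R)$ in a continuous family of multiplicities.

\begin{definition}
Let $(R,\m)$ be a local ring of characteristic $p>0$ and dimension $d$, and let $s>0$. The \emph{$s$-multiplicity} of $R$ is $e_s(R)=h_s(R)/\mathcal H_d(s)$, where
\[h_s(R)=\lim_{q\to\infty}\frac{\lambda\big(R/(\m^{\lceil sq\rceil}+\m^{[q]})\big)}{q^d}\]
and $\mathcal H_d(s)$ is the value of the same limit for a regular local ring of dimension $d$.
\end{definition}

We have $e_s(R)=e(R)$ for $s\leq 1$, while for large $s$ we get the Hilbert-Kunz multiplicity. The latter does not decrease under flat extensions \cite{Han99}. Thus Lech's inequality is now known at both ends of the family, and one may ask about the values in between.

Our main result, Theorem \ref{thm:flat}, says that in characteristic $p$, if the closed fiber is Cohen-Macaulay, then
\[e(S)\geq (1+\ecodim S-\ecodim R)\,e(R).\]
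This contains both the multiplicity inequality and the embedding codimension inequality. When $R$ is regular it is Abhyankar's inequality for Cohen-Macaulay rings \cite{Abh67}. The same theorem shows that the fiber is a complete intersection whenever $e(S)<3e(R)$. From it we deduce, with no hypothesis on the fiber, that \eqref{eq:hironaka} holds for all large $t$, and for all $t$ if $e(S)<4e(R)$. We do not settle \eqref{eq:hironaka} in low degrees when $e(S)\geq 4e(R)$, nor the inequality $e_s(R)\leq e_s(S)$ for every $s$. Apart from Remark \ref{rem:char0}, our results are confined to characteristic $p$.

Several ingredients come from earlier work. The use of Cohen factorizations and Frobenius to turn $e(S)$ into a limit of Euler characteristics is due to Ma \cite{Ma17}. The vector bundles of Section \ref{sec:dutta}, and the idea of pairing them with a truncated complex, come from Eisenbud and Schreyer \cite{ES09}. They were combined with Frobenius, for graded rings, in \cite{Ma23} and \cite{IMW22}. We use nothing from \cite{OAI26} and have not compared our method with the proof given there. The simplest case of Theorem \ref{thm:dutta} already implies Lech's conjecture in characteristic $p$, and we claim no novelty for that case.

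The sections are arranged as follows. In Section \ref{sec:dutta} we bound the Dutta multiplicity of a short complex from below. In Section \ref{sec:flat} we apply the bound to flat extensions. In Section \ref{sec:hilbert} we draw the consequences for Hilbert functions and for $s$-multiplicity. In Section \ref{sec:examples} we give examples showing that the bounds are sharp.

\section{The Dutta Multiplicity of a Short Complex}\label{sec:dutta}

We start with a limit that extends Hilbert-Kunz multiplicity from ideals of finite projective dimension to complexes.

\begin{definition}
Let $(D,\m)$ be a local ring of characteristic $p>0$ and dimension $n\geq 1$. A \emph{short complex} over $D$ is a complex
\[F:\quad 0\to F_n\xrightarrow{\partial_n}\cdots\to F_1\xrightarrow{\partial_1}F_0\to 0\]
of finitely generated free modules whose homology has finite length. We write $\beta_i$ for the rank of $F_i$ and $\chi$ for the alternating sum of the lengths of homology. The complex $F^{[q]}$ is obtained by raising all matrix entries to the $q$th power. For a finitely generated module $M$, set
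\[\chi_\infty(F;M)=\lim_{q\to\infty}\frac{\chi(F^{[q]}\otimes M)}{q^n}.\]
The \emph{Dutta multiplicity} of $F$ is $\chi_\infty(F)=\chi_\infty(F;D)$.
\end{definition}

The limit exists, and it vanishes if $\dim M<n$ \cite{Sei89}. Since it is additive in $M$, we have
\begin{equation}\label{eq:assoc}
\chi_\infty(F;M)=\sum_{\dim D/\p=n}\lambda(M_\p)\,\chi_\infty(F\otimes D/\p).
\end{equation}
Localizing at a minimal prime shows that
\begin{equation}\label{eq:ranks}
\sum_{i}(-1)^i\beta_i=0.
\end{equation}

\begin{theorem}\label{thm:dutta}
Let $F$ be a short complex over $D$, and let $\fa$ be an $\m$-primary ideal. Suppose that $\gamma_1,\ldots,\gamma_n$ are positive integers with $\partial_i(F_i)\subseteq \fa^{\gamma_i}F_{i-1}$. Set $\delta_0=0$ and $\delta_i=\gamma_1+\cdots+\gamma_i$. Then for $0\leq j\leq n$,
\[\chi_\infty(F)\geq \beta_j\,e(\fa)\cdot\frac{1}{n!}\prod_{i\neq j}|\delta_i-\delta_j|.\]
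\end{theorem}

For a pure graded resolution over a polynomial ring, the two sides are equal by the Herzog-K\"uhl equations. In the absence of a grading, we will twist $F^{[q]}$ on a blowup until its hypercohomology is asymptotically concentrated in degree zero. The theorem will then follow from the nonnegativity of a length. We first describe the bundles used for the twisting.

Fix real numbers $a_1<\cdots<a_{n-1}$, and put $a_0=-\infty$ and $a_n=\infty$. Let $\pi:(\PP^1)^{n-1}\to\PP^{n-1}$ be the map over $\mathbb F_p$ given by multiplying binary linear forms. It is finite and flat of degree $(n-1)!$, and $\pi^*\cO(1)=\cO(1,\ldots,1)$. Hence
\[W_q=\pi_*\cO(\lfloor a_1q\rfloor,\ldots,\lfloor a_{n-1}q\rfloor)\]
is a vector bundle of rank $(n-1)!$. When $n=1$, both spaces are points.

\begin{lemma}\label{lem:bundles}
Let $k$ be an infinite field of characteristic $p$, let $\cG$ be a coherent sheaf on $\PP^{n-1}_k$ of generic rank $r$, and let $C>0$. The first two estimates below are uniform over integers $u$ with $|u|\leq Cq$.
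\begin{enumerate}[(i)]
\item $\chi(\cG\otimes W_q(-u))=r\prod_{l=1}^{n-1}(a_lq-u)+O(q^{n-2})$.
\item For $0\leq l\leq n-1$, we have $h^l(\cG\otimes W_q(-u))=O(q^{n-2})$ unless $a_lq<u\leq a_{l+1}q$.
\item There is a constant $C_0$ such that $h^l(\cG\otimes W_q(-u))=0$ whenever $l\geq 1$ and $u\leq -C_0q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $n=1$ is trivial, so let $n\geq 2$ and $Z=(\PP^1_k)^{n-1}$. By the projection formula, the cohomology in question is that of $(\pi^*\cG)(m)$ on $Z$, where $m=(m_1,\ldots,m_{n-1})$ and $m_l=\lfloor a_lq\rfloor-u$.

If $\cK$ is a coherent sheaf on $Z$ whose support has dimension $b$, then $h^l(\cK(m))=O((1+|m|)^b)$. This is clear for $b=0$. For $b>0$, a general fiber of each projection $Z\to\PP^1$ misses the associated points of $\cK$. Restricting to that fiber and using induction, we see that changing one coordinate of $m$ by $1$ changes $h^l(\cK(m))$ by $O((1+|m|)^{b-1})$. The claim follows.

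For large $v$ there is an injection $\cO(-v,\ldots,-v)^{r}\to\pi^*\cG$ whose cokernel has support of dimension at most $n-2$. Therefore
\[h^l\big((\pi^*\cG)(m)\big)=r\,h^l(\cO(m))+O(q^{n-2}).\]
By the K\"unneth formula, $\chi(\cO(m))=\prod_l(m_l+1)$. Moreover, $H^l(\cO(m))$ can be nonzero only if $m_1,\ldots,m_l\leq -2$ and $m_{l+1},\ldots,m_{n-1}\geq 0$. This proves (i) and (ii).

For (iii), resolve $\pi^*\cG$ on the left by finite sums of line bundles. Once every coordinate of $m$ is large, the first $n$ terms of the resolution have no higher cohomology after twisting by $m$. The same is then true of $\pi^*\cG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dutta}]
After replacing $D$ by $D[Y]_{\m D[Y]}$, we may assume that the residue field $k$ is infinite. Let $(z_1,\ldots,z_n)$ be a reduction of $\fa$, and choose $w$ such that $\fa^{u+w}\subseteq (z)^u$ for all $u\geq 0$. Put $e=e(\fa)$.

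Let $X=\Proj\bigoplus_u (z)^u\subseteq\PP^{n-1}_D$, and let $E$ be the exceptional divisor. Then $\cO_X(E)=\cO_X(-1)$, and $X\setminus E$ is the punctured spectrum of $D$. The $\m$-adic filtration of $\cO_E$ is finite. Its factors are coherent sheaves on $\PP^{n-1}_k$ whose generic ranks add up to $e$. So Lemma \ref{lem:bundles} holds for $\cG=\cO_E$, with $r=e$ and with lengths in place of dimensions.

Consider the polynomial
\[\Pi(x)=\prod_{i\neq j}(\delta_i-x),\]
which has $n$ distinct real roots. Let $a_1<\cdots<a_{n-1}$ be the roots of its derivative, so that $\Pi'(x)=-n\prod_l(a_l-x)$. The $l$th root of $\Pi$ is $\delta_{l-1}$ or $\delta_l$. Rolle's theorem therefore gives
\begin{equation}\label{eq:interlace}
\delta_{l-1}<a_l<\delta_{l+1}\qquad(1\leq l\leq n-1).
\end{equation}
Form $W_q$ with these numbers, and let $V(u)=W_q|_X\otimes\cO_X(uE)$. We have $V(u-1)\subseteq V(u)$, with quotient $W_q(-u)|_E$.

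Let $q$ be large, and set $t_i=\delta_iq-iw$, so that $0=t_0<t_1<\cdots<t_n$. The entries of $\partial_i^{[q]}$ lie in $\fa^{\gamma_iq}\subseteq (z)^{t_i-t_{i-1}}$. Hence the sheaves
\[\cF_i=F_i\otimes V(t_i)\]
form a complex $\cF$ under the differentials $\partial_i^{[q]}$. We place $\cF_i$ in cohomological degree $-i$. This complex is exact off $E$, so the modules $\HH^m(X,\cF)$ have finite length. We first compute their Euler characteristic $\chi(\cF)$, and then show that only $\HH^0$ matters.

\smallskip
\emph{Step 1: the Euler characteristic.} For a coherent sheaf $\cG$ on $X$, let $\psi(\cG)$ be the Euler characteristic of the hypercohomology of $F^{[q]}\otimes\cG$. The function $\psi$ is additive. By \eqref{eq:ranks}, it vanishes on sheaves supported on $E$, so $\psi(\cO_X(uE))=\psi(\cO_X)$ for all $u$. The cone of $D\to R\Gamma(X,\cO_X)$ has cohomology of finite length, so \eqref{eq:ranks} also gives $\psi(\cO_X)=\chi(F^{[q]})$. The Grothendieck group of $\PP^{n-1}_{\mathbb F_p}$ is generated by the line bundles $\cO(u)$. It follows that
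\[\psi(V(0))=(n-1)!\,\chi(F^{[q]}).\]

Now $F^{[q]}\otimes V(0)$ is a subcomplex of $\cF$, and the quotient has terms $F_i\otimes V(t_i)/V(0)$. By Lemma \ref{lem:bundles}(i),
\[\chi\big(V(t_i)/V(0)\big)=e\sum_{u=1}^{t_i}\prod_{l}(a_lq-u)+O(q^{n-1})=\frac{e\,q^n}{n}\big(\Pi(0)-\Pi(\delta_i)\big)+O(q^{n-1}).\]
We multiply by $(-1)^i\beta_i$ and add. The terms $\Pi(0)$ cancel by \eqref{eq:ranks}, and $\Pi(\delta_i)=0$ for $i\neq j$. Since $(-1)^j\Pi(\delta_j)=\prod_{i\neq j}|\delta_i-\delta_j|$, we obtain
\begin{equation}\label{eq:euler}
\chi(\cF)=(n-1)!\,\chi(F^{[q]})-\frac{e\,q^n}{n}\,\beta_j\prod_{i\neq j}|\delta_i-\delta_j|+O(q^{n-1}).
\end{equation}

\smallskip
\emph{Step 2: $\lambda(\HH^m(X,\cF))=O(q^{n-1})$ for $m>0$.} By the hypercohomology spectral sequence, it is enough to bound $\lambda(H^l(X,V(t_i)))$ for $i+1\leq l\leq n-1$. Serre vanishing gives $H^l(X,V(u))=0$ for $u\ll 0$, and Lemma \ref{lem:bundles}(iii) extends this to all $u\leq -C_0q$. Hence
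\[\lambda\big(H^l(X,V(t_i))\big)\leq\sum_{-C_0q<u\leq t_i}\lambda\big(H^l(E,W_q(-u))\big).\]
In this sum $u\leq\delta_iq\leq\delta_{l-1}q<a_lq$, by \eqref{eq:interlace}. So each of the $O(q)$ terms is $O(q^{n-2})$, by Lemma \ref{lem:bundles}(ii).

\smallskip
\emph{Step 3: $\lambda(\HH^m(X,\cF))=O(q^{n-1})$ for $m<0$.} Each localization $F_{z_l}$ is contractible. So there is an $N_0$ such that every $z_l^{N_0}$ is null-homotopic on $F$. Applying Frobenius, we see that $z_l^{N_0q}$ is null-homotopic on $F^{[q]}$. Because $t_i\leq t_{i+1}$, the same homotopy acts on $\cF$.

On the chart where $z_l$ defines $E$, the inclusion $\cF\to\cF(N_0qE)$ is identified with multiplication by $z_l^{N_0q}$. This inclusion, and each of its twists, is therefore zero on cohomology sheaves. The cohomology sheaves induce a filtration on hypercohomology with at most $n+1$ steps, and each such map shifts that filtration by one step. Thus, with $N=(n+1)N_0q$, the map $\HH^m(X,\cF)\to\HH^m(X,\cF(NE))$ is zero.

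It follows that $\HH^m(X,\cF)$ is a quotient of $\HH^{m-1}(X,\cF(NE)/\cF)$. For $m<0$, it now suffices to bound
\[\sum_{t_i<u\leq t_i+N}\lambda\big(H^l(E,W_q(-u))\big)\qquad\text{for }0\leq l\leq i-2.\]
By \eqref{eq:interlace} we have $a_{l+1}<\delta_{l+2}\leq\delta_i$. So $u>t_i>a_{l+1}q$ once $q$ is large. Again each of the $O(q)$ terms is $O(q^{n-2})$.

\smallskip
Steps 2 and 3 give $\chi(\cF)=\lambda(\HH^0(X,\cF))+O(q^{n-1})$. The length here is nonnegative. Dividing \eqref{eq:euler} by $(n-1)!\,q^n$ and letting $q\to\infty$ proves the theorem.
\end{proof}

We will need two facts about a finitely generated module $M$ with a finite free resolution $G$ over a local ring $B$ of characteristic $p$.
\begin{enumerate}[(F1)]
\item The complex $G^{[q]}$ is acyclic \cite[Theorem I.1.7]{PS73}.
\item If $B$ is a complete intersection and $M$ has finite length, then $\chi(G^{[q]})=q^{\dim B}\lambda(M)$ \cite[Theorem 1.9]{Dut83}.
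\end{enumerate}
They give the following consequence of the theorem. The second inequality is of the kind proved for graded rings in \cite{IMW22}.

\begin{corollary}
Let $M$ be a $D$-module of finite length and finite projective dimension.
\begin{enumerate}[(i)]
\item If $M=D/I$ with $I\subseteq\m^t$ and $t\geq 1$, then $e_{HK}(I)\geq\binom{n+t-1}{n}e(D)$.
\item If $D$ is a complete intersection, then $\binom{n}{j}\lambda(M)\geq\beta_j(M)\,e(D)$ for all $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:dutta} to the minimal resolution of $M$, with $\fa=\m$. For (i), take $\gamma=(t,1,\ldots,1)$ and $j=0$, and use (F1). For (ii), take $\gamma=(1,\ldots,1)$ and use (F2).
\end{proof}

\section{Multiplicity of Flat Extensions}\label{sec:flat}

The multiplicity of a Cohen-Macaulay local ring bounds its embedding codimension, its type, and the number of its defining equations. We now show that the ratio $e(S)/e(R)$ plays the same role for a flat homomorphism. If the completion of a local ring $A$ is $P/J$ with $P$ regular, we write $\cid A$ for the minimal number of generators of $J$ minus the height of $J$. This is the \emph{complete intersection defect} of $A$, and it does not depend on the presentation.

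\begin{theorem}\label{thm:flat}
Let $(R,\m)\to(S,\n)$ be a flat local homomorphism of local rings of characteristic $p>0$ whose closed fiber $S_0=S/\m S$ is Cohen-Macaulay. Set
\[\rho=e(S)/e(R)\qquad\text{and}\qquad c=\ecodim S-\ecodim R.\]
Then $c\geq 0$, and the following statements hold.
\begin{enumerate}[(i)]
\item $\rho\geq c+1$.
\item If $\rho<3$, then $S_0$ is a complete intersection.
\item If $c\geq 1$, then $\type S_0\leq\rho-1$ and $\cid S_0\leq(\rho-1)(\rho-2)/2$.
\item If $c\geq 2$ and $S_0$ is Gorenstein, then $\rho\geq c+2$.
\end{enumerate}
In particular, if $e(R)=e(S)$, then $\ecodim R=\ecodim S$ and $S_0$ is a complete intersection.
\end{theorem}

We begin with some reductions. Let $y_1,\ldots,y_f\in\n$ lift a system of parameters of $S_0$. The map $R[Y_1,\ldots,Y_f]_{(\m,Y)}\to S$ with $Y_i\mapsto y_i$ is flat by the fiberwise criterion. Its closed fiber is $S_0/(y)$, which has the same type and the same defect as $S_0$. The numbers $\rho$ and $c$ are unchanged. We may also replace $S$ by $S[Y]_{\n S[Y]}$ and complete both rings. So for the rest of this section we assume:
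\begin{equation}\label{eq:setup}
\text{$R$ and $S$ are complete of the same dimension $d$, and $S/\n$ is infinite.}
\end{equation}

The first lemma presents $S$ by equations of order at least two. It is a form of the factorization used in \cite{Ma17}.

\begin{lemma}\label{lem:factor}
There is a factorization $R\to T\to S=T/J$ through a complete local ring $T$ that is flat over $R$ and has regular closed fiber $P=T/\m T$. Let $a=\dim P$. Then $0\leq c\leq a$, and there are $f_1,\ldots,f_{a-c}\in J$, forming a regular sequence on $P$, such that the ring $U=T/(f_1,\ldots,f_{a-c})$ has the following properties.
\begin{enumerate}[(i)]
\item $U$ is flat over $R$, and its closed fiber is a complete intersection of dimension $c$.
\item $\dim U=d+c$ and $e(U)\geq e(R)$.
\item $JU$ lies in the square of the maximal ideal of $U$, and $\pd_US=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The factorization exists by \cite[Theorem 1.1]{AFH94}. Let $x_1,\ldots,x_a\in T$ lift regular parameters of $P$. Then $R[X_1,\ldots,X_a]_{(\m,X)}\to T$ is flat and its closed fiber is a field, so these two rings have the same Hilbert function. Thus
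\[e(T)=e(R),\qquad \dim T=d+a,\qquad \edim T=\edim R+a.\]
Both $T$ and $S$ are flat over $R$. So the minimal $T$-resolution of $S$ reduces modulo $\m$ to the minimal $P$-resolution of the artinian ring $S_0$. Hence $\pd_TS=a$.

Suppose that $f_1,\ldots,f_i\in J$ have been chosen to form a regular sequence on $P$, and that $T_i=T/(f_1,\ldots,f_i)$ satisfies
\[\edim T_i=\edim T-i\qquad\text{and}\qquad\pd_{T_i}S=a-i.\]
By the local flatness criterion, the $f$'s form a regular sequence on $T$, and $T_i$ is flat over $R$. Let $\n_i$ be the maximal ideal of $T_i$, and suppose that $JT_i\not\subseteq\n_i^2$. Then $S$ is not free over $T_i$, so $i<a$. The ring $T_i/\m T_i$ is thus Cohen-Macaulay of positive dimension, and $J$ generates an ideal primary to its maximal ideal.

By prime avoidance, there is an $f_{i+1}\in J$ that lies outside $\n_i^2$ and is regular on $T_i/\m T_i$. Factoring out a nonzerodivisor in $\n_i\setminus\n_i^2$ that kills a module lowers the projective dimension of that module by one \cite[(27.5)]{Nag62}. So the construction continues.

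When it stops, we have $JT_i\subseteq\n_i^2$. Therefore $\edim S=\edim T_i=\edim R+a-i$, that is, $a-i=c$. Put $U=T_i$. Factoring out a nonzerodivisor cannot lower the multiplicity, so $e(U)\geq e(T)=e(R)$.
\end{proof}

From now on we write $J$ also for $JU$. Let $G$ be the minimal $U$-free resolution of $S$, and let $\beta_i$ be the rank of $G_i$. The next proposition transfers Theorem \ref{thm:dutta} to $G$.

\begin{proposition}\label{prop:key}
Suppose that $c\geq1$, and that for each $i$ the entries of the $i$th differential of $G$ lie in the $\gamma_i$th power of the maximal ideal of $U$, where $\gamma_i\geq1$. Set $\delta_0=0$ and $\delta_i=\gamma_1+\cdots+\gamma_i$. Then for $0\leq j\leq c$,
\[\rho\geq\frac{\beta_j}{c!}\prod_{i\neq j}|\delta_i-\delta_j|.\]
\end{proposition}

\begin{proof}
Let $y=y_1,\ldots,y_d\in U$ lift the generators of a minimal reduction of $\n$, and let $K(y)$ be the Koszul complex on $y$ over $U$. We estimate $\chi(G^{[q]}\otimes K(y))$ in two ways. We use throughout Serre's theorem that the Euler characteristic of a Koszul complex is the corresponding multiplicity, and in particular is nonnegative.

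By (F1), the complex $G^{[q]}$ resolves $U/J^{[q]}$. The Associativity Formula gives
\begin{equation}\label{eq:first}
\chi(G^{[q]}\otimes K(y))=e(y;U/J^{[q]})=\sum_\q\lambda\big((U/J^{[q]})_\q\big)\,e(y;U/\q),
\end{equation}
where $\q$ runs over the primes containing $J$ with $\dim U/\q=d$.

Fix such a $\q$. Its contraction $\p$ to $R$ is a minimal prime, because $S$ is flat over $R$. Let $B=U_\q/\p U_\q$. Since $U_\q$ is flat over the artinian ring $R_\p$, it has a filtration with $\lambda(R_\p)$ factors, each isomorphic to $B$. If a flat local homomorphism from a complete local ring has complete intersection closed fiber, then all its fibers are locally complete intersections \cite{Tab84}. So $B$ is a complete intersection, and $\dim B\leq\dim U-d=c$. By flatness, $G\otimes B$ resolves $S_\q/\p S_\q$. Now (F2) yields
\[\lambda\big((U/J^{[q]})_\q\big)=\lambda(R_\p)\,\chi(G^{[q]}\otimes B)\leq q^c\,\lambda(R_\p)\,\lambda(S_\q/\p S_\q)=q^c\lambda(S_\q).\]
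Substituting in \eqref{eq:first}, we get
\begin{equation}\label{eq:upper}
\chi(G^{[q]}\otimes K(y))\leq q^c\,e(y;S)=q^c\,e(S).
\end{equation}

For the second estimate, let $D=U/(y)$. The complex $G\otimes D$ has length $c$ and has nonzero homology of finite length. The New Intersection Theorem \cite{PS73} gives $\dim D\leq c$, and the opposite inequality is clear. So $G\otimes D$ is a short complex over $D$.

The Koszul homology modules $H_l(y;U)$ are $D$-modules, and
\[\chi(G^{[q]}\otimes K(y))=\sum_l(-1)^l\chi\big(G^{[q]}\otimes H_l(y;U)\big).\]
For a prime $\p$ of $D$ with $\dim D/\p=c$, set
\[\mu_\p=\sum_l(-1)^l\lambda(H_l(y;U)_\p).\]
This is the Euler characteristic of a localization of $K(y)$, so $\mu_\p\geq0$. Write $\kappa$ for the right side of the inequality to be proved. By \eqref{eq:assoc}, and by Theorem \ref{thm:dutta} applied over each $D/\p$,
\begin{equation}\label{eq:lower}
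\lim_{q\to\infty}\frac{\chi(G^{[q]}\otimes K(y))}{q^c}=\sum_\p\mu_\p\,\chi_\infty(G\otimes D/\p)\geq\kappa\sum_\p\mu_\p\,e(D/\p).
\end{equation}

Finally, let $z=z_1,\ldots,z_c\in U$ generate a reduction of the maximal ideal of $D$. Then $y,z$ is a system of parameters of $U$, and
\[\sum_\p\mu_\p\,e(D/\p)=\sum_l(-1)^le\big(z;H_l(y;U)\big)=\chi(K(y,z))=e(y,z;U)\geq e(U)\geq e(R).\]
Together with \eqref{eq:upper} and \eqref{eq:lower}, this shows that $e(S)\geq\kappa\,e(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We have seen that $c\geq0$. If $c=0$, then $S=U$, so $\rho\geq1$ and $S_0$ is a complete intersection. Suppose that $c\geq1$.

By Lemma \ref{lem:factor}(iii), we may take $\gamma=(2,1,\ldots,1)$ in Proposition \ref{prop:key}. Then $\delta=(0,2,3,\ldots,c+1)$. The case $j=0$ gives $\rho\geq c+1$, which is (i). The other cases give
\begin{equation}\label{eq:betti}
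\beta_j\leq\frac{j}{j+1}\binom{c}{j}\rho\qquad(1\leq j\leq c).
\end{equation}

The complex $G/\m G$ is the minimal resolution of $S_0$ over the $c$-dimensional Gorenstein ring $U/\m U$. Hence $\type S_0=\beta_c$. By \eqref{eq:betti} and (i),
\[\type S_0\leq\rho-\frac{\rho}{c+1}\leq\rho-1.\]
The kernel of $P\to S_0$ has height $a$ and is generated by $(a-c)+\beta_1$ elements. Therefore
\[\cid S_0\leq\beta_1-c\leq c\left(\frac\rho2-1\right)\leq\frac{(\rho-1)(\rho-2)}{2}.\]
This proves (iii). If $\rho<3$, the last expression is less than $1$, and (ii) follows.

For (iv), note that $J$ contains a regular sequence of length $c$, obtained by lifting a system of parameters of $U/\m U$. So $J$ is perfect, the dual of $G$ resolves $\omega=\Ext^c_U(S,U)$, and $S\cong\Ext^c_U(\omega,U)$. In particular, $\omega$ has annihilator $J$. If $S_0$ is Gorenstein, then $\beta_c=1$, so the entries of the last differential of $G$ generate this annihilator. For $c\geq2$ we may thus take $\gamma=(2,1,\ldots,1,2)$. Then $\delta=(0,2,3,\ldots,c,c+2)$, and the case $j=0$ gives $\rho\geq c+2$.
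\end{proof}

\section{Hilbert Functions and $s$-Multiplicity}\label{sec:hilbert}

Theorem \ref{thm:flat} divides flat extensions into two kinds. Either the multiplicity grows by a definite factor, or the defining equations have one of a few explicit forms. In the first case we can compare leading coefficients, and in the second we can deform the equations.

\begin{theorem}\label{thm:hironaka}
Let $R\to S$ be any flat local homomorphism of local rings of characteristic $p>0$, and let $f=\dim S-\dim R$. Then
\[H^{(f+1)}_R(t)\leq H^{(1)}_S(t)\]
for all sufficiently large $t$. If $e(S)<4e(R)$, then the inequality holds for every $t\geq0$.
\end{theorem}

The deformation argument is contained in the next lemma. For Hilbert functions and complete intersection fibers, the conclusion is Lech's \cite{Lec64}.

\begin{lemma}\label{lem:deform}
Let $(R,\m)\to(S,\n)$ be a flat local homomorphism in characteristic $p$ with $\dim R=\dim S$. Suppose that $e(S)<4e(R)$, or that $S/\m S$ is Gorenstein and $e(S)<6e(R)$. Then for all $t\geq1$ and all $q$,
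\[\lambda\big(R/(\m^t+\m^{[q]})\big)\leq\lambda\big(S/(\n^t+\n^{[q]})\big).\]
\end{lemma}

\begin{proof}
We may assume \eqref{eq:setup}, and we keep the notation of Lemma \ref{lem:factor}. By Theorem \ref{thm:flat}, either $c\leq2$, or $c=3$ and the fiber is Gorenstein. Let $\ell$ be a coefficient field of $T$, let $\n_T$ be the maximal ideal of $T$, and put $\fb=\n_T^t+\n_T^{[q]}$.

Consider a family of ideals $J_\tau\subseteq T$, for $\tau\in\ell$, whose generators are polynomials in $\tau$ with coefficients in $T$. The length of $T/(\fb+J_\tau)$ is the corank of a matrix over $\ell$ whose entries are polynomials in $\tau$. So it takes its minimum value for all but finitely many $\tau$.

We first claim that for any $g_1,\ldots,g_a\in\n_T$,
\begin{equation}\label{eq:aelements}
\lambda\big(T/(\fb+(g_1,\ldots,g_a))\big)\geq\lambda\big(R/(\m^t+\m^{[q]})\big).
\end{equation}
Let $x_1,\ldots,x_a$ lift regular parameters of $P$, and use the family $(g_1+\tau x_1,\ldots,g_a+\tau x_a)$. For all but finitely many $\tau$, these elements are regular parameters of $P$. The quotient of $T$ by them is then flat over $R$, and its maximal ideal is generated by $\m$. For such $\tau$, the length in question equals the right side of \eqref{eq:aelements}. This proves the claim.

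It remains to find a family with $J_0=\ker(T\to S)$ such that $J_\tau$ is generated by $a$ elements of $\n_T$ for every $\tau\neq0$. If $c\leq1$, the constant family works.

If $c=2$, the Hilbert-Burch theorem shows that the kernel is generated by $f_1,\ldots,f_{a-2}$ and the maximal minors of a $b\times(b+1)$ matrix $M$ with entries in $\n_T$. Let $M_0$ have an identity block of size $b-1$ in its upper left corner and zeros elsewhere. Define $J_\tau$ by replacing $M$ with $M+\tau M_0$. For $\tau\neq0$, row and column operations turn this matrix into the direct sum of an identity matrix and a $1\times2$ matrix with entries in $\n_T$. So its maximal minors generate the same ideal as two elements of $\n_T$.

If $c=3$ and the fiber is Gorenstein, we use the Buchsbaum-Eisenbud theorem \cite[Theorem 2.1]{BE77}. The kernel is generated by $f_1,\ldots,f_{a-3}$ and the submaximal Pfaffians of an alternating matrix $M$ of odd size with entries in $\n_T$. Let $M_0$ be the direct sum of an invertible alternating matrix over $\ell$ and the $3\times3$ zero matrix. For $\tau\neq0$, the matrix $M+\tau M_0$ is congruent to the direct sum of an invertible matrix and an alternating $3\times3$ matrix with entries in $\n_T$. So its submaximal Pfaffians generate the same ideal as three elements of $\n_T$.
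\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hironaka}]
For large $t$, both sides are polynomials of degree $\dim S$, and the ratio of their leading coefficients is $e(S)/e(R)$. So if $e(S)\geq4e(R)$, the inequality holds for large $t$.

Suppose that $e(S)<4e(R)$. We may assume that $S$ is complete. Choose a minimal prime $\q$ of $\m S$ with $\dim S/\q=f$. Then $R\to S_\q$ is flat and local, and $\dim S_\q=\dim R$. Since $S$ is excellent, Bennett's inequality \cite[Theorem 2]{Ben70} gives
\[H^{(f+1)}_{S_\q}\leq H^{(1)}_S.\]
Comparing leading coefficients, we find that $e(S_\q)\leq e(S)<4e(R)$. Lemma \ref{lem:deform}, applied with $q\geq t$, shows that $H^{(1)}_R\leq H^{(1)}_{S_\q}$. Summing $f$ times gives $H^{(f+1)}_R\leq H^{(f+1)}_{S_\q}\leq H^{(1)}_S$.
\end{proof}

The same division into two cases applies to $s$-multiplicity.

\begin{corollary}
Let $R\to S$ be a flat local homomorphism in characteristic $p$ with $\dim R=\dim S=d\geq1$. Then $e_s(R)\leq e_s(S)$ for $0<s\leq4^{1/d}$. The inequality holds for every $s>0$ in each of the following cases.
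\begin{enumerate}[(i)]
\item $e(S)<4e(R)$, or $e(S)\geq d!\,e(R)$.
\item $d\leq2$.
\item $d=3$ and the closed fiber is Gorenstein.
\end{enumerate}
\end{corollary}

\begin{proof}
For $s\leq1$ the claim is that $e(R)\leq e(S)$, which holds by Theorem \ref{thm:flat}. Let $s\geq1$. Whenever Lemma \ref{lem:deform} applies, it gives $h_s(R)\leq h_s(S)$ directly.

In general we have $e_s(R)\leq e(R)$. To see this, we may take $R$ complete with infinite coefficient field $k$, and let $(z)$ be a minimal reduction of $\m$. Then $R$ has rank $e(R)$ over $k[[z]]$. So $e_s(R)\leq e_s((z))=e(R)$, by \cite[Corollaries 3.8 and 3.9, Proposition 3.11]{Tay18}.

On the other hand, $h_s(S)\geq h_1(S)=e(S)/d!$. Hence $e_s(R)\leq e_s(S)$ as soon as
\[d!\,\mathcal H_d(s)\leq e(S)/e(R).\]
We have $\mathcal H_d(s)\leq\min\{1,s^d/d!\}$. So in each of the listed situations, either this condition or Lemma \ref{lem:deform} applies.
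\end{proof}

\begin{remark}\label{rem:char0}
Let $X\to Y$ be a flat morphism of schemes of finite type over an algebraically closed field of characteristic zero, and let $x\in X$ be a closed point with image $y$. Spread these data out over a finitely generated $\mathbb Z$-algebra. After inverting one element, the morphism is flat and the associated graded rings along the sections $x$ and $y$ are free over the base. Reduction modulo a maximal ideal then gives a flat local homomorphism in positive characteristic with the same two Hilbert functions. So Theorem \ref{thm:hironaka} holds for $\cO_{Y,y}\to\cO_{X,x}$. So does Theorem \ref{thm:flat}(i), when the fiber has dimension zero.
\end{remark}

\section{Examples}\label{sec:examples}

We finish by showing that the bounds of Theorem \ref{thm:flat} are attained over every complete base ring, and that its hypothesis on the fiber is needed. Here $k$ is a field of characteristic $p$.

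\begin{example}[Rational Normal Curves]
Let $c\geq1$, and let $V=k[[x,xy,\ldots,xy^{c+1}]]$ be the cone over the rational normal curve of degree $c+1$. This ring is Cohen-Macaulay of multiplicity $c+1$, embedding codimension $c$, and type $c$. It is defined by $\binom{c+1}{2}$ quadrics, so $\cid V=\binom c2$.

Let $R$ be any complete local ring with coefficient field $k$, and let $S=R\mathbin{\widehat\otimes}_kV$. The Hilbert series of $S$ is the product of those of $R$ and $V$. Therefore $\rho=c+1$, and all the inequalities in parts (i) and (iii) of Theorem \ref{thm:flat} are equalities. The case $c=2$ shows that the constant $3$ in part (ii) cannot be increased. Replacing $V$ by an artinian Gorenstein algebra with Hilbert function $(1,c,1)$ gives equality in part (iv).
\end{example}

\begin{example}
The ratio $\rho$ need not be an integer, and $\rho=1$ does not force the fiber to be regular. Let $R=k[[u,v]]/(u^2-v^3)$. Adjoining a square root of $u$ gives $k[[x,v]]/(x^4-v^3)$, with $\rho=3/2$. Adjoining a square root of $v$ gives $k[[u,y]]/(u^2-y^6)$, with $\rho=1$. In both cases $c=0$, and the closed fiber is a complete intersection of length two.
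\end{example}

\begin{example}
For the homomorphism $k\to k[[x,y]]/(x^2,xy)$ we have $\rho=1$ and $c=1$. So Theorem \ref{thm:flat} fails if the fiber is not assumed to be Cohen-Macaulay. Theorem \ref{thm:hironaka} still applies, since it makes no assumption on the fiber.
\end{example}

\end{document}
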